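# Exponential mixing via controllability, without observability of the noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuksin, Nersesyan and Shirikyan proved mixing for systems with bounded degenerate noise that are controllable to a point, and left the rate open. We prove that the rate is exponential. Under their hypotheses the Markov operator is in fact compact on the Hölder spaces of exponent less than one, and no regularity of the noise densities is needed. For analytic systems we also replace their central hypothesis, almost sure controllability of the linearisation, by a deterministic condition that does not involve the law of the noise. As a consequence, the 2D Navier–Stokes system with any viscosity mixes exponentially under bounded random forces that act on four Fourier modes and are $C^\infty$ in time.

## 1. Introduction

### 1.1. Setting and known results

Let $H,E$ be separable real Hilbert spaces and let $S:H\times E\to H$ be of class $C^1$. Consider the Markov chain
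$$u_k=S(u_{k-1},\eta_k),$$
where the $\eta_k$ are i.i.d. and their law $\ell$ has compact support $K$. We restrict the chain to a compact set $X\subset H$ with $S(X\times K)\subset X$. Write $u_n=S_n(u_0;\eta_1,\dots,\eta_n)$, and let $P$ be the Markov operator. The chain is *exponentially mixing* if there are a probability measure $\mu$ and constants $C,c>0$ such that
$$\|P^{*n}\lambda-\mu\|_L^*\le Ce^{-cn}$$
for all $n$ and all initial laws $\lambda$ on $X$. Here $\|\cdot\|_L^*$ is the dual-Lipschitz norm.

The hypotheses of [KNS2] are as follows.

- **(H1)** $S$ is a $C^2$ map into a space compactly embedded in $H$, and is analytic in $\eta$. Its derivatives are bounded on bounded sets.
- **(H2)** There is $\hat u\in X$ such that, for each $\varepsilon>0$ and some $n=n(\varepsilon)$, every $u\in X$ can be steered $\varepsilon$-close to $\hat u$ by $n$ controls from $K$.
- **(H3)** For every $u\in X$, the operator $D_\eta S(u,\eta)$ has dense range for $\ell$-a.e. $\eta$.
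- **(H4)** $\ell$ is the law of $\sum_j b_j\xi_je_j$, where $(e_j)$ is an orthonormal basis and the $\xi_j$ are independent with Lipschitz densities. As in [KNS1], the $b_j$ are non-zero.

Theorem 1.1 of [KNS2] deduces uniqueness of the stationary measure and convergence to it. The rate is stated there as an open problem. Exponential rates are known in the following related situations.

- In [KNS1], (H2) is replaced by global contraction towards a point. Chen, Xiang and Zhang [CXZ] recently dropped analyticity from this criterion and allowed $D_uS$ to be a compact perturbation of a contraction. They keep global contraction, (H3) and (H4).
- Shirikyan [Sh] assumes (H2), but replaces (H3) by local stabilisability for every value of the noise. See also [KZ].
- For Gaussian white noise, Hairer and Mattingly [HM] treated the Navier–Stokes system. Liu and Lu [LL] obtained a general spectral gap criterion based on accessibility and the analogue of (H3).

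When the noise acts on a fixed small number of modes, these works verify (H3) or its analogue by using roughness of the noise in time. The noise is either white or *observable* in the sense of [KNS1, KNS2]. A continuous path is never observable.

### 1.2. New results

For a finite measure $\nu$ on $E$, let $\nu_z$ denote its translate by $z$. The *directions of continuity* of $\ell$ (see [Bg]) form the linear space
$$F=\{z\in E:\ \|\ell_{tz}-\ell\|\to0\text{ as }t\to0\},$$
where $\|\cdot\|$ is the total variation norm.

Suppose that $\ell$ is the law of $\sum b_j\xi_je_j$, where the $e_j$ have dense span, $b_j\ne0$, and the $\xi_j$ are independent with *arbitrary* densities. Then $F$ is dense, because translation is continuous in $L^1(\mathbb R)$.

Let $A_n$ and $B_n$ be the derivatives of $S_n$ in $u$ and in $\omega=(\eta_1,\dots,\eta_n)$. Define
$$\kappa_n(u,\omega)=\inf_{Z\subset F^n\text{ finite}}\ \sup_{\|v\|\le1}\ \min_{z\in Z}\|A_nv+B_nz\|.$$
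This measures the part of the linearisation that shifts of the noise cannot cancel. Our basic hypothesis is:

**(L)** For every $u\in X$ there is $n\ge1$ with $\mathbb E\log\kappa_n(u,\cdot)<0$. The value $-\infty$ is allowed.

Let $C^\gamma$ be the space of $\gamma$-Hölder functions on $X$, with norm $\|g\|_\infty+[g]_\gamma$.

**Theorem A.** *Assume (L).*

1. *There are $\gamma\in(0,1)$, an integer $\tau\ge1$, constants $C,c>0$ and a finite-rank projection $\Pi$ such that $\|P^{\tau n}-\Pi\|_{C^\gamma\to C^\gamma}\le Ce^{-cn}$. There are finitely many ergodic stationary measures.*
2. *The following are equivalent:*
   - *(i) the chain is exponentially mixing;*
   - *(ii) (H2) holds;*
   - *(iii) for all $u,u'\in X$ and $\varepsilon>0$ there are $n$ and $\omega,\omega'\in K^n$ with $\|S_n(u;\omega)-S_n(u';\omega')\|<\varepsilon$.*
3. *If $\kappa_1(u,\cdot)=0$ a.s. for every $u\in X$, then $P$ is compact on $C^\gamma$ for every $\gamma\in(0,1)$.*

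If $F$ is dense, $A_n$ is compact and $B_n$ has dense range, then $\kappa_n=0$. This answers the question of [KNS2].

**Corollary.** *Under (H1)–(H4) the chain is exponentially mixing, and $P$ is compact on $C^\gamma$ for all $\gamma\in(0,1)$. For exponential mixing it suffices that (H2) holds, $D_uS$ is compact, $F$ is dense, and for each $u\in X$ some $B_n(u,\cdot)$ has dense range with positive probability.*

The main result dispenses with (H3) altogether. By a *submanifold of finite codimension* we mean a non-empty zero set of an analytic submersion from an open subset of $E$ to some $\mathbb R^N$, $N\ge0$.

**Theorem B.** *Let $S$ be real analytic. Suppose that, for some $q_0\in(0,1)$, the operator $D_uS$ is at each point of $X\times K$ the sum of a compact operator and an operator of norm at most $q_0$. Assume:*

**(G)** *For every $u\in X$, every submanifold of finite codimension in $E$ contains a point $\eta$ at which $D_\eta S(u,\eta)$ has dense range.*

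*If $F$ is dense in $E$, then (L) holds.*

The points required by (G) need not belong to $K$. For example, let $E=l^2$, $H=\mathbb R\oplus l^2$, and
$$S(u,\eta)=S_0(u)+\bigl(\tfrac12\|\eta\|^2,\ (\eta^j/j)_{j\ge1}\bigr),$$
where $S_0$ is analytic with bounded finite-dimensional range. The range of $D_\eta S$ is dense exactly when $\sum j^2|\eta^j|^2=\infty$. Such $\eta$ form a dense set that is invariant under adding finitely supported sequences, so (G) follows from the implicit function theorem. For the noise $\eta^j=2^{-j}\xi_j$, with $\xi_j$ independent and uniform on $[-1,1]$, Theorem B applies although the range is dense at no point of $K$.

We apply Theorem B to equations of the form
$$\partial_tu-\nu\Delta u+\mathcal N(u)=h(x)+\eta(t,x),\tag{1}$$
where $\nu>0$ and $h$ is smooth. We consider two cases.

- **(RD)** $x\in\mathbb T^d$ with any $d\ge1$, and $\mathcal N(u)=f(u)$ is a polynomial of any odd degree $p\ge3$ with positive leading coefficient.
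- **(NS)** $x\in\mathbb T^2$, all fields are divergence-free with zero mean, $\mathcal N(u)$ is the Leray projection of $(u\cdot\nabla)u$, and $p=2$.

Let $\mathcal H$ be a finite-dimensional space of smooth functions. The restrictions of $\eta$ to the intervals $[k-1,k)$ are i.i.d. elements of $E=L^2(0,1;\mathcal H)$, and $S$ is the time-one map. Put $\mathcal H_0=\mathcal H$ and
$$\mathcal H_{k+1}=\mathcal H_k+\operatorname{span}\{D^p\mathcal N(y,\varphi_1,\dots,\varphi_{p-1}):y\in\mathcal H_k,\ \varphi_i\in\mathcal H\}.$$
We call $\mathcal H$ *saturating* if $\bigcup_k\mathcal H_k$ is dense in $L^2$. For (RD), an example is $\operatorname{span}\{1,\cos x_i,\sin x_i\}$ [KNS2]. For (NS), an example is the span of $l^\perp\cos(l\cdot x)$ and $l^\perp\sin(l\cdot x)$ with $l=(1,0),(1,1)$ [HM].

We take $H=H^s$ for any integer $s>\max(1,d/2)$. The set $X$ is the closure in $H$ of $S(\mathsf B\times K)$, where $\mathsf B$ is any sufficiently large closed ball about $0$ in $L^2$.

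**Theorem C.** *Let $\mathcal H$ be saturating, and let $\ell$ be any compactly supported law on $E$ for which $F$ is dense. Then (L) holds for every $\nu$ and $h$. Thus there are finitely many ergodic stationary measures, and exponential mixing is equivalent to (H2). Exponential mixing holds in each of the following cases:*

- *(a) (NS), if $h=0$ and $0\in K$;*
- *(b) (RD), if $0\in K$ and conditions (S) and (C) of [KNS2] hold: there are finitely many equilibria, and controls from $K$ steer each of them into the basin of one fixed asymptotically stable equilibrium;*
- *(c) (RD), whenever the stationary measure is unique;*
- *(d) (RD), if $K$ contains a constant function larger than a threshold depending only on $f$ and $h$.*

For instance, take the series above with $e_j\in C_c^\infty((0,1);\mathcal H)$, uniform $\xi_j\in[-1,1]$, and $b_j$ decaying fast enough. The force is then $C^\infty$ in $(t,x)$, with all derivatives bounded. For such degenerate forces I know of no earlier proof even of uniqueness in case (a).

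Our constants are not explicit. We do not treat unbounded noise, and Theorem C requires infinitely many random parameters per unit time.

**Method.** Theorem A rests on the fact that shifting the noise by $tz$, with $z\in F$, costs only $o(t^\gamma)$ when tested against Hölder functions. Cancelling a compact derivative by finitely many noise directions is an idea from [HM, KNS1], developed further in [LLL, LL].

For Theorem B, it is enough that the noise be transversal to the stable manifolds. These manifolds form families of finite box dimension, while (G) makes tangency to any one of them a phenomenon of infinite codimension. Tangency therefore has probability zero.

## 2. A Doeblin–Fortet inequality

The first lemma adapts the telescoping argument behind Marchaud's inequality.

**Lemma 1.** *Let $\gamma\in(0,1)$, $z\in F$ and $s_0>0$, and let $K'\subset K$ be Borel. Then*
$$\int_{K'}\bigl(G(\eta+tz)-G(\eta)\bigr)\,\ell(d\eta)=o(t^\gamma)\qquad(t\downarrow0),$$
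*uniformly over continuous $G:E\to\mathbb R$ such that $|G(\eta+sz)-G(\eta+s'z)|\le|s-s'|^\gamma$ for $\eta\in K$ and $s,s'\in[0,s_0]$.*

*Proof.* Put $\nu=1_{K'}\ell$. For a Lipschitz function $\chi:E\to[0,1]$,
$$\|\nu_{sz}-\nu\|\le2\|\chi-1_{K'}\|_{L^1(\ell)}+\|\ell_{sz}-\ell\|+\operatorname{Lip}(\chi)\|sz\|.$$
Such functions approximate $1_{K'}$ in $L^1(\ell)$. Hence $\varpi(t):=\sup_{0\le s\le t}\|\nu_{sz}-\nu\|\to0$ as $t\to0$.

Let $\Delta(\eta)=G(\eta+tz)-G(\eta)$, and let $M$ be an integer with $Mt\le s_0$. For $0\le j<M$ we have $|\Delta|\le t^\gamma$ on $K+jtz$, so
$$\Bigl|\int\Delta\,d\nu_{jtz}-\int\Delta\,d\nu\Bigr|\le t^\gamma\varpi(Mt).$$
The sum $\sum_{j<M}\int\Delta\,d\nu_{jtz}$ telescopes to $\int(G(\eta+Mtz)-G(\eta))\,d\nu$, whose modulus is at most $(Mt)^\gamma$. Therefore
$$\Bigl|\int\Delta\,d\nu\Bigr|\le t^\gamma\bigl(M^{\gamma-1}+\varpi(Mt)\bigr).$$
Let $t\to0$ and then $M\to\infty$. ∎

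Put $\theta_n(\gamma)=\sup_{u\in X}\mathbb E\,\kappa_n(u,\cdot)^\gamma$.

**Proposition 2.** *For all $\gamma\in(0,1)$, $n\ge1$ and $\varepsilon>0$ there is $C$ such that*
$$[P^ng]_\gamma\le(\theta_n(\gamma)+\varepsilon)[g]_\gamma+C\|g\|_\infty\qquad(g\in C^\gamma).\tag{2}$$

*Proof.* The elements of $F^n$ are directions of continuity of $\ell^{\otimes n}$. Replacing $S$ by $S_n$, we may assume $n=1$, and we drop this index.

We estimate $Pg(u')-Pg(u)$ for nearby $u,u'\in X$. Multiplying by a phase and taking the real part, we may assume that $g$ is real and $[g]_\gamma\le1$. Extend $g$ to $H$ with the same Hölder constant by McShane's formula.

For finite $Z\subset F$, the function $\kappa^Z=\sup_{\|v\|\le1}\min_{z\in Z}\|Av+Bz\|$ is continuous. It decreases to $\kappa$ as $Z$ exhausts a countable dense subset of $F$. Fix $u_*\in X$ and choose $Z$ with
$$\int\kappa^Z(u_*,\eta)^\gamma\,\ell(d\eta)\le\theta(\gamma)+\varepsilon .$$
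By compactness there are a finite Borel partition $(K_i)$ of $K$, points $\zeta_i\in K_i$, and a neighbourhood $U$ of $u_*$ such that
$$\|A(u,\eta)-A(u_*,\zeta_i)\|+\max_{z\in Z}\|(B(u,\eta)-B(u_*,\zeta_i))z\|\le\varepsilon\qquad(u\in U,\ \eta\in K_i).$$

Let $u\in U\cap X$ and $u'=u+tv\in X$, with $\|v\|=1$ and $t>0$. Choose $z_i\in Z$ minimising $\|A(u_*,\zeta_i)v+B(u_*,\zeta_i)z\|$. For $\eta\in K_i$,
$$\|A(u,\eta)v+B(u,\eta)z_i\|\le\kappa^Z(u_*,\eta)+2\varepsilon .$$
The first-order Taylor expansion of $S$ is uniform over base points in the compact set $X\times K$. So for $t$ below a threshold independent of $u,v,\eta$,
$$\|S(u',\eta+tz_i)-S(u,\eta)\|\le t\bigl(\kappa^Z(u_*,\eta)+3\varepsilon\bigr).$$

With $G=g(S(u',\cdot))$, write
$$Pg(u')-Pg(u)=\sum_i\int_{K_i}\bigl(G(\eta)-G(\eta+tz_i)\bigr)d\ell+\sum_i\int_{K_i}\bigl(G(\eta+tz_i)-g(S(u,\eta))\bigr)d\ell .$$
The second sum has modulus at most $t^\gamma(\theta(\gamma)+\varepsilon+(3\varepsilon)^\gamma)$. Since $DS$ is bounded near $X\times K$, Lemma 1 applies to a fixed multiple of $G$. There are finitely many pairs $(K_i,z)$, so the first sum is $o(t^\gamma)$ uniformly in $g,u,v$.

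Cover $X$ by finitely many sets $U$ and rename $\varepsilon$. We obtain $\delta>0$ such that
$$|Pg(u')-Pg(u)|\le(\theta(\gamma)+\varepsilon)[g]_\gamma\|u-u'\|^\gamma\quad\text{whenever }\|u-u'\|\le\delta.$$
This gives (2) with $C=2\delta^{-\gamma}$. ∎

## 3. Proof of Theorem A

Let $L\ge1$ bound $\|D_uS\|$ on $X\times K$. Then $\kappa_n\le L^n$. As an infimum of continuous functions, $\kappa_n$ is upper semicontinuous. Moreover,
$$\kappa_{n+k}(u,(\omega,\omega'))\le\kappa_n(u,\omega)\,\kappa_k(S_n(u;\omega),\omega').\tag{3}$$
To see this, take numbers $r,r'$ exceeding the two factors, and corresponding finite sets $Z,Z'$. Let $A',B'$ be the derivatives for the last $k$ steps. Given $\|v\|\le1$, choose $z\in Z$ with $A_nv+B_nz=rv'$ and $\|v'\|\le1$. Then choose $z'\in Z'$ with $\|A'v'+B'z'\|\le r'$. By the chain rule, $A_{n+k}v+B_{n+k}(z,rz')=r(A'v'+B'z')$, which proves (3).

**Part 1.** As $\gamma\downarrow0$, the function $(\kappa_n^\gamma-1)/\gamma$ decreases to $\log\kappa_n$. By (L), each $u$ therefore has $n$ and $\gamma$ with $\mathbb E\kappa_n(u,\cdot)^\gamma<1$. This expectation is upper semicontinuous in $u$, by Fatou's lemma.

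Compactness and Jensen's inequality now give $\gamma\in(0,1)$, $n_0$ and $q<1$ such that each $u$ has some $n\le n_0$ with $\mathbb E\kappa_n(u,\cdot)^\gamma\le q$. By (3),
$$\theta_k(\gamma)\le q\max_{1\le n\le n_0}\theta_{k-n}(\gamma)\qquad(k>n_0).$$
Hence $\theta_k(\gamma)\to0$.

Thus $P$ is bounded on $C^\gamma$, does not increase the sup norm, and has a power satisfying (2) with a factor less than one. The unit ball of $C^\gamma$ is compact in $C(X)$. The Ionescu Tulcea–Marinescu theorem [IM] gives
$$P^n=\sum_j\lambda_j^n\Pi_j+Q^n.$$
Here the sum is finite, $|\lambda_j|=1$, the $\Pi_j$ are the finite-rank eigenprojections, and $Q$ has spectral radius less than one.

Each $\lambda_j$ is a root of unity. Indeed, let $Pg=\lambda_jg$ with $|g(u)|=\max|g|=1$. For the chain started at $u$ we have $g(u_n)=\lambda_j^ng(u)$ a.s., so $P^n(g^k)(u)=\lambda_j^{kn}g(u)^k$. The Cesàro means of $\lambda_j^{-kn}P^n$ therefore do not tend to zero. So every power $\lambda_j^k$ lies in the finite set $\{\lambda_i\}$.

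Take for $\tau$ a common order of the $\lambda_j$, and put $\Pi=\sum\Pi_j$. Stationary measures lie in the finite-dimensional range of $\Pi^*$. Distinct ergodic ones are mutually singular, hence linearly independent. So there are finitely many.

**Part 2.** Assume (i), and take $\hat u\in\operatorname{supp}\mu$. Let $g\ge0$ be Lipschitz, positive at $\hat u$, and supported in the open $\varepsilon$-ball about $\hat u$. For large $n$ we have $P^ng>0$ on $X$, which gives (ii). Clearly (ii) implies (iii).

Assume (iii), and let $g$ be a real function in the range of $\Pi$, so that $P^\tau g=g$. The sets where $g$ attains its maximum and its minimum are invariant under $S_\tau(\cdot;\omega)$ for all $\omega\in K^\tau$. Apply (iii) to one point from each set, and append fewer than $\tau$ common controls to make the total time a multiple of $\tau$. By uniform continuity, the two sets are at distance zero. Hence $g$ is constant.

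So $\Pi g=\int g\,d\mu$, where $\mu$ is any stationary measure; one exists because $X$ is compact. Since $P1=1$, Part 1 gives
$$\Bigl\|P^ng-\int g\,d\mu\Bigr\|_{C^\gamma}\le Ce^{-c'n}\|g\|_{C^\gamma}\quad\text{for all }n,$$
with $c'=c/\tau$. This implies (i).

**Part 3.** Here $\theta_1(\gamma)=0$. A bounded sequence in $C^\gamma$ has a uniformly convergent subsequence $(g_j)$. Applying (2) to $g_j-g_k$ with arbitrarily small $\varepsilon$ shows that $(Pg_j)$ is Cauchy in $C^\gamma$. ∎

## 4. Stable manifolds form finite-dimensional families

In Sections 4–6 we assume the hypotheses of Theorem B. By compactness there are $\rho_0>0$ and $L\ge1$ with the following property. For $(u,\eta)\in X\times K$, the map $S(\cdot,\eta)$ extends holomorphically to the $\rho_0$-ball about $u$ in the complexification $H_{\mathbb C}$, with first and second derivatives bounded by $L$.

Let $\mathbf P=\ell^{\otimes\mathbb N}$. For $x=(u,\omega)\in X\times K^{\mathbb N}$, with $\omega=(\eta_1,\eta_2,\dots)$, put
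$$Tx=(S(u,\eta_1),(\eta_2,\eta_3,\dots)).$$
Write $f_k=S(\cdot,\eta_k)$, $f^k=f_k\circ\dots\circ f_1$ and $u_k=f^k(u)$. Let $\mathsf A_k=Df_k(u_{k-1})$ and $\mathsf A_{k,j}=\mathsf A_k\cdots\mathsf A_{j+1}$.

Fix an ergodic stationary measure $\mu$. Then $\mu\otimes\mathbf P$ is invariant and ergodic for $T$ [Ki]. Put $\lambda(x,v)=\limsup_n n^{-1}\log\|\mathsf A_{n,0}v\|$. We use the multiplicative ergodic theorem in the following form ([Ru] for compact operators, [GQ] in general).

> There is a non-random set $\Sigma\subset(\log q_0,\infty)$, with no accumulation point in this interval, such that for a.e. $x$ all values of $\lambda(x,\cdot)$ exceeding $\log q_0$ belong to $\Sigma$. For each $b>\log q_0$, the space $\{v:\lambda(x,v)<b\}$ is closed, is measurable in $x$, and has finite non-random codimension.

Choose $0<\beta<\alpha<-\log q_0$ with $[-\alpha,-\beta]\cap\Sigma=\varnothing$. Put
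$$V(x)=\{v:\lambda(x,v)<-\alpha\},\qquad m=\operatorname{codim}V(x),\qquad V_k=V(T^kx).$$
Let $\pi_k$ and $\pi_k^\perp$ be the orthogonal projections onto $V_k$ and $V_k^\perp$. The preimage of $V_k$ under $\mathsf A_k$ is $V_{k-1}$. Hence the maps $\bar{\mathsf A}_{k,j}=\pi_k^\perp\mathsf A_{k,j}:V_j^\perp\to V_k^\perp$ are invertible and form a cocycle.

The next lemma and Step 1 of Proposition 4 are standard Pesin theory (compare [Ru]). We prove them in the form needed.

**Lemma 3.** *There is a Borel set $\mathcal R$ of full $\mu\otimes\mathbf P$-measure such that, for $x\in\mathcal R$, $\varepsilon>0$ and $0\le j\le k$,*
$$\|\mathsf A_{k,j}|_{V_j}\|\le C_{x,\varepsilon}\,e^{\varepsilon j-\alpha(k-j)},\qquad\|\bar{\mathsf A}_{k,j}^{-1}\|\le C_{x,\varepsilon}\,e^{\varepsilon j+\beta(k-j)}.\tag{4}$$

*Proof.* Suppose $\chi$ is a finite measurable function and $\chi\circ T-\chi$ is bounded on one side. Then $\chi(T^jx)/j\to0$ a.e., because the limit exists by Birkhoff's theorem and is zero in measure.

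The function $C_1(x)=\max(1,\sup_ne^{\alpha n}\|\mathsf A_{n,0}|_{V_0}\|)$ is finite by the uniform boundedness principle. It satisfies $C_1(x)\le Le^\alpha C_1(Tx)$. Taking $\chi=\log C_1$ gives the first bound.

Let $m\ge1$, and let $\bar\lambda\ge-\infty$ be the smallest exponent of the cocycle $\bar{\mathsf A}$. By the finite-dimensional Oseledets theorem, $n^{-1}\log\|\bar{\mathsf A}_{n,0}^{-1}\|\to-\bar\lambda$, and some non-zero $v\in V_0^\perp$ has exponent $\bar\lambda$ for this cocycle. We have
$$\mathsf A_{n,0}v=\bar{\mathsf A}_{n,0}v+\sum_{j=1}^n\mathsf A_{n,j}\pi_j\mathsf A_j\bar{\mathsf A}_{j-1,0}v.$$
With the first bound, this gives $\lambda(x,v)\le\max(\bar\lambda,-\alpha)$. Since $v\notin V_0$, we have $\lambda(x,v)>-\beta$, and so $\bar\lambda>-\beta$.

Thus $C_2(x)=\sup_ne^{-\beta n}\|\bar{\mathsf A}_{n,0}^{-1}\|$ is finite. The identity $\bar{\mathsf A}_{n+1,1}^{-1}=\bar{\mathsf A}_{1,0}\bar{\mathsf A}_{n+1,0}^{-1}$ gives $C_2(Tx)\le Le^\beta C_2(x)$. Taking $\chi=\log C_2$ gives the second bound. ∎

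Consider a family of holomorphic maps into $\mathbb C^m$, defined on a common open complex ball with real centre and real at real points. Call the family *thin* if it is uniformly bounded and, for some $D<\infty$, it can be covered by $O(\delta^{-D})$ sets of diameter at most $\delta$ in the sup norm, as $\delta\to0$.

**Proposition 4.** *Let $m\ge1$ and fix $\omega$. The set $\mathcal R_\omega=\{u:(u,\omega)\in\mathcal R\}$ is a countable union of sets $\mathcal R'$ with the following property. There are a complex ball $\mathcal B\supset\mathcal R'$ and a thin family $\{\Psi_u\}_{u\in\mathcal R'}$ on $\mathcal B$ such that $D\Psi_u$ is everywhere surjective and $\ker D\Psi_u(u)=V(u,\omega)$.*

*Proof.* Put $c=(\alpha-\beta)/4$ and $a=\beta+3c$. All spaces are complexified. In Steps 1 and 2, $u\in\mathcal R_\omega$ is fixed and constants may depend on it.

*Step 1: the stable manifold.* Suppose $v_k=\mathsf A_kv_{k-1}+g_k$ for $1\le k\le n$. The components $y_k=\pi_k^\perp v_k$ and $s_k=\pi_kv_k$ satisfy
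$$y_k=\bar{\mathsf A}_{n,k}^{-1}y_n-\sum_{j=k+1}^n\bar{\mathsf A}_{j,k}^{-1}\pi_j^\perp g_j,\qquad s_k=\mathsf A_{k,0}s_0+\sum_{j=1}^k\mathsf A_{k,j}\pi_j(\mathsf A_jy_{j-1}+g_j).\tag{5}$$
For $\beta<b<\alpha$ and $b'>b$, it follows that
$$\max_{k\le n}e^{bk}\|v_k\|\le C\Bigl(\|s_0\|+e^{b'n}\|y_n\|+\max_{k\le n}e^{b'k}\|g_k\|\Bigr),\tag{6}$$
with $C$ independent of $n$. Indeed, let $M$ be the bracket and use (4) with $\varepsilon=(b'-b)/2$. The first formula in (5) gives $\|y_k\|\le CMe^{(\varepsilon-b')k}$. The second then gives $\|s_k\|\le CMe^{-bk}$.

Let $\mathcal Y_b$ be the space of sequences with norm $\sup_ke^{bk}\|v_k\|$. Take $n=\infty$ in (5) and omit the term with $y_n$. By the same estimates, this defines a bounded operator $\mathcal G:V_0\times\mathcal Y_{2a}\to\mathcal Y_a$ that solves the recursion with the given $s_0$ and $(g_k)$.

Put $r_k(v)=f_k(u_{k-1}+v)-u_k-\mathsf A_kv$. Then $r_k(0)=0$ and $\|Dr_k(v)\|\le L\|v\|$. So $\mathbf r(v)=(r_k(v_{k-1}))_k$ is holomorphic from a ball in $\mathcal Y_a$ to $\mathcal Y_{2a}$, with zero derivative at $0$. The implicit function theorem gives a holomorphic solution $v(s)\in\mathcal Y_a$ of $v=\mathcal G(s,\mathbf r(v))$ for small $s\in V_0$. It is real for real $s$ and has norm $O(\|s\|)$.

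The sequence $u_k+v_k(s)$ is a trajectory. Moreover $v_0(s)=s+\sigma(s)$, where $\sigma(s)\in V_0^\perp$ and $\sigma(s)=O(\|s\|^2)$. For small $s\in V_0$ and $y\in V_0^\perp$, define $\psi(u+s+y)=y-\sigma(s)$. Then $\ker D\psi(u)=V_0$, and for $q$ near $u$,
$$\psi(q)=0\quad\Longrightarrow\quad\|f^kq-u_k\|\le Ce^{-ak}\|q-u\|\quad\text{for all }k.\tag{7}$$

*Step 2: a finite-time converse.* We claim that, for small $\rho$ and all $n$,
$$\|f^kp-u_k\|\le\rho e^{-ak}\ \ (0\le k\le n)\quad\Longrightarrow\quad\|\psi(p)\|\le Ce^{-cn}.\tag{8}$$
Write $p=u+s+y$. Put $q=u+s+\sigma(s)$ and $v_k=f^kp-f^kq$. Then $s_0=0$ and $v_0=\psi(p)$. By (7), $\|v_n\|\le C\rho e^{-an}$, and the recursion of Step 1 holds with $\|g_k\|\le C\rho e^{-ak}\|v_{k-1}\|$. Apply (6) with $b=a-2c$ and $b'=a-c$. For small $\rho$ the last term is absorbed into the left side, which proves (8).

*Step 3: common coordinates.* From a fixed countable dense family of $m$-dimensional real subspaces, choose $W$ complementary to $V_0$. Write $p=p'+p''\in W^\perp\oplus W$. By the implicit function theorem, the set $\{\psi=0\}$ is a holomorphic graph $p''=\mathsf g_u(p')$ near $u$. Put
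$$\Psi_u(p)=p''-\mathsf g_u(p')\in W_{\mathbb C}\cong\mathbb C^m.$$
Its derivative is everywhere surjective and has kernel $V_0$ at $u$. Also $\|\Psi_u\|\le C\|\psi\|$ near $u$.

By (7) and (8), there is an integer $J>1/\rho_0$ such that $\mathsf g_u$ is defined on $\{\|q'-u'\|<1/J\}$ and the following hold.

- **(P1)** If $q=q'+\mathsf g_u(q')$, then $\|f^kq-f^ku\|\le Je^{-ak}\|q'-u'\|$ for all $k\ge0$.
- **(P2)** If $\|f^kp-f^ku\|<e^{-ak}/J$ for $0\le k\le n$, then $\|\Psi_u(p)\|\le Je^{-cn}$.

Put $r=1/(6J^2)$, and choose a point $o$ from a fixed countable dense subset of $H$ with $\|u-o\|<r$. Let $\mathcal R'$ consist of all $u$ with given data $(W,J,o)$. Let $\mathcal B$ be the complex $r$-ball about $o$. By (P1) with $k=0$, the maps $\Psi_u$, $u\in\mathcal R'$, are uniformly bounded on $\mathcal B$.

*Step 4: counting.* Let $u,\tilde u\in\mathcal R'$. Put $p=o'+\mathsf g_u(o')$ and $\tilde p=o'+\mathsf g_{\tilde u}(o')$, and suppose that
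$$\|p-\tilde p\|\le Jr(Le^a)^{-n}.\tag{9}$$
By induction, $\|f^kp-f^k\tilde p\|\le L^k\|p-\tilde p\|\le Jre^{-ak}$ for $k\le n$. The induction is legitimate because both points stay within $2Jr<\rho_0$ of $f^ku$.

Let $\|q'-o'\|<r$ and $\tilde q=q'+\mathsf g_{\tilde u}(q')$. Compare the trajectories of $\tilde q,\tilde u,\tilde p,p,u$ in this order, using (P1). For $k\le n$ this gives
$$\|f^k\tilde q-f^ku\|\le(2+1+1+1)Jre^{-ak}<e^{-ak}/J.$$
By (P2), $\|\mathsf g_{\tilde u}(q')-\mathsf g_u(q')\|=\|\Psi_u(\tilde q)\|\le Je^{-cn}$. So (9) implies $\sup_{\mathcal B}\|\Psi_u-\Psi_{\tilde u}\|\le Je^{-cn}$.

The points $\mathsf g_u(o')$ lie in a bounded subset of the real $m$-dimensional space $W$. Hence $\mathcal R'$ splits into $O((Le^a)^{mn})$ classes within which (9) holds. The family is therefore thin, with $D=m(a+\log L)/c$. ∎

## 5. A Sard lemma for thin families

For a map $\phi$ on a complex ball $U\subset E_{\mathbb C}$, let $\operatorname{Crit}\phi$ be the set of real $\eta\in U$ at which $D\phi(\eta):E\to\mathbb R^m$ is not surjective.

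**Proposition 5.** *Let $\Phi$ be a thin family on $U$. Suppose that no set $\operatorname{Crit}\phi$, $\phi\in\Phi$, contains a submanifold of finite codimension. If $F$ is dense, then $\bigcup_{\phi\in\Phi}\operatorname{Crit}\phi$ is contained in an $\ell$-null Borel set.*

The union may be uncountable. Step 1 below uses the Jacobian extensions of Thom and Boardman [Bd].

*Proof.* Fix a sequence $(z_j)\subset F$ with dense span, and let $\partial_j$ be the derivative along $z_j$. A *differential polynomial* is a polynomial with integer coefficients in finitely many symbols $\partial_{j_1}\cdots\partial_{j_k}\phi^i$. These polynomials form a countable ring on which the $\partial_j$ act. Write $Q[\phi]$ for the function obtained by substituting $\phi$ in $Q$.

*Step 1.* Fix $\phi\in\Phi$ and $\eta_0\in\operatorname{Crit}\phi$, and let
$$I=\{Q:Q[\phi](\eta_0)=0\}.$$
We claim that the differentials $dQ[\phi](\eta_0)$, $Q\in I$, span an infinite-dimensional space.

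Suppose instead that the differentials of $Q_1,\dots,Q_N\in I$ form a basis of the span, where $N\ge0$. Near $\eta_0$, the equations $Q_1[\phi]=\dots=Q_N[\phi]=0$ define a connected analytic submanifold $M$ of codimension $N$. By density, there are indices $j_1,\dots,j_N$ with $\det(\partial_{j_k}Q_i[\phi](\eta_0))\ne0$. For each $j$, define
$$\mathcal D_jQ=\det\begin{pmatrix}\partial_{j_1}Q_1&\cdots&\partial_{j_N}Q_1&\partial_jQ_1\\ \vdots&&\vdots&\vdots\\ \partial_{j_1}Q_N&\cdots&\partial_{j_N}Q_N&\partial_jQ_N\\ \partial_{j_1}Q&\cdots&\partial_{j_N}Q&\partial_jQ\end{pmatrix}.$$
This is again a differential polynomial. If $Q\in I$, then at $(\phi,\eta_0)$ the last row is a linear combination of the others. Hence $\mathcal D_jI\subset I$.

Expanding along the last row shows that $(\mathcal D_jQ)[\phi]$ is the derivative of $Q[\phi]$ along an analytic vector field $\Xi_j$ that does not depend on $Q$. This field annihilates every $Q_i[\phi]$, so it is tangent to $M$. The vector $\Xi_j(\eta_0)$ is a non-zero multiple of the projection of $z_j$ onto $T_{\eta_0}M$ along $\operatorname{span}(z_{j_1},\dots,z_{j_N})$. The vectors $\Xi_j(\eta_0)$ therefore span a dense subspace of $T_{\eta_0}M$.

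Let $Q\in I$. Since $\mathcal D_jI\subset I$, every function $\Xi_{i_1}\cdots\Xi_{i_k}Q[\phi]$ vanishes at $\eta_0$. Suppose that, in a chart, the derivatives of $Q[\phi]|_M$ of order less than $k$ vanish at $\eta_0$. Then $\Xi_{i_1}\cdots\Xi_{i_k}Q[\phi](\eta_0)$ equals the $k$-th derivative evaluated on $\Xi_{i_1}(\eta_0),\dots,\Xi_{i_k}(\eta_0)$, so that derivative vanishes too. By induction and analyticity, $Q[\phi]=0$ on $M$.

All $m\times m$ minors of the matrix $(\partial_j\phi^i)$ belong to $I$. Hence $M\subset\operatorname{Crit}\phi$, contrary to the hypothesis. This proves the claim.

*Step 2.* Let $D$ be a covering exponent of $\Phi$, and fix an integer $N>D$. By Step 1, each pair $(\phi,\eta_0)$ as above has a tuple $\mathbf Q\in I^N$ and a space $G=\operatorname{span}(z_{j_1},\dots,z_{j_N})$ such that $D\mathbf Q[\phi](\eta_0):G\to\mathbb R^N$ is invertible.

By continuity of the derivative, there are an integer $J$ and an open real ball $U'\ni\eta_0$ such that
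$$\|\eta-\tilde\eta\|\le J\,|\mathbf Q[\phi](\eta)-\mathbf Q[\phi](\tilde\eta)|\qquad(\eta,\tilde\eta\in U',\ \eta-\tilde\eta\in G).\tag{10}$$
We take $U'$ from a countable base, at positive distance from the complement of $U$.

There are countably many data $(\mathbf Q,G,J,U')$; fix one. Let $\Phi'$ be the closure in the sup norm of the set of $\phi\in\Phi$ satisfying (10). It is compact, has covering numbers $O(\delta^{-D})$, and its elements satisfy (10). By the Cauchy inequalities, $\phi\mapsto\mathbf Q[\phi]|_{U'}$ is Lipschitz on $\Phi'$ in the sup norms. Hence
$$\Lambda=\{\eta\in U':\mathbf Q[\phi](\eta)=0\text{ for some }\phi\in\Phi'\}$$
is relatively closed in $U'$. It suffices to prove $\ell(\Lambda)=0$.

Suppose $\eta,\tilde\eta\in\Lambda$ correspond to $\phi,\tilde\phi\in\Phi'$, and $\eta-\tilde\eta\in G$. By (10),
$$\|\eta-\tilde\eta\|\le J\,|\mathbf Q[\tilde\phi](\tilde\eta)-\mathbf Q[\phi](\tilde\eta)|\le C\|\phi-\tilde\phi\|_\infty .$$
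So each slice $\Lambda\cap(\eta+G)$ is covered by $O(\delta^{-D})$ sets of diameter $O(\delta)$. As $\dim G=N>D$, each slice is Lebesgue null.

By Fubini's theorem, $\ell_z(\Lambda)=0$ for Lebesgue-a.e. $z\in G$. Since $G\subset F$ is finite-dimensional, $\|\ell_z-\ell\|\to0$ as $z\to0$ in $G$. Therefore $\ell(\Lambda)=0$. ∎

## 6. Proof of Theorem B

**Step 1: transversality.** Let $\mu$ be an ergodic stationary measure. We show that
$$D_\eta S(u,\eta_1)E+V(Tx)=H\quad\text{for }\mu\otimes\mathbf P\text{-a.e. }x=(u,\eta_1,\eta_2,\dots).\tag{11}$$
This is trivial if $m=0$, so let $m\ge1$. Fix $u$ and $\omega'=(\eta_2,\eta_3,\dots)$, and take a piece $\mathcal R'\subset\mathcal R_{\omega'}$ from Proposition 4.

The set $\{\eta\in E:S(u,\eta)\in\mathcal B\}$ is covered by countably many complex balls $U$, with real centres, that $S(u,\cdot)$ maps holomorphically into $\mathcal B$. On each $U$ the maps $\phi_w=\Psi_w\circ S(u,\cdot)$, $w\in\mathcal R'$, form a thin family. Since $D\Psi_w$ is surjective, a point where $D_\eta S(u,\cdot)$ has dense range is not critical for $\phi_w$. By (G), Proposition 5 applies.

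Now suppose that $w=S(u,\eta_1)$ lies in $\mathcal R'$ and that the equality in (11) fails. Then $\eta_1\in\operatorname{Crit}\phi_w$, because $\ker D\Psi_w(w)=V(w,\omega')$. Such $\eta_1$ therefore form an $\ell$-null set. There are countably many pieces, $Tx\in\mathcal R$ almost surely, and the event in (11) is measurable. Fubini's theorem gives (11).

**Step 2: decay of $\kappa_n$.** Let $x$ satisfy (11), with $Tx\in\mathcal R$. Since $F$ is dense and $V(Tx)$ is closed of finite codimension, there is a finite-dimensional $G\subset F$ with $B_1G+V(Tx)=H$. Hence there is a bounded linear map $R:H\to G$ with $(A_1+B_1R)H\subset V(Tx)$.

The image of the unit ball under $R$ is totally bounded. In the definition of $\kappa_n$, take finite sets approximating the controls $(Rv,0,\dots,0)$. By (4),
$$\kappa_n(x)\le\|\mathsf A_{n,1}(A_1+B_1R)\|\le C_xe^{-\alpha n}.$$
Thus
$$\limsup_nn^{-1}\log\kappa_n<0\qquad\mu\otimes\mathbf P\text{-a.e.}\tag{12}$$
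By ergodic decomposition, (12) holds for every stationary $\mu$.

**Step 3: all initial points.** We argue as in the semi-uniform ergodic theorem [SS]. The functions $\chi_n(u)=\mathbb E\log\kappa_n(u,\cdot)$ are upper semicontinuous and bounded above by $n\log L$. By (3), $\chi_{n+k}\le\chi_n+P^n\chi_k$.

Suppose (L) fails at $u$, so that $\chi_n(u)\ge0$ for all $n$. Then
$$\sum_{n=1}^NP^n\chi_k(u)\ge\sum_{n=1}^N\bigl(\chi_{n+k}(u)-\chi_n(u)\bigr)\ge-\sum_{n=1}^k\chi_n(u).$$
Let $\mu$ be a weak limit point of $N^{-1}\sum_{n=1}^NP^{*n}\delta_u$. It is stationary, and upper semicontinuity gives $\int\chi_k\,d\mu\ge0$ for every $k$. On the other hand, (12) and Fatou's lemma give $\limsup_kk^{-1}\int\chi_k\,d\mu<0$. This contradiction proves (L). ∎

## 7. Proof of Theorem C

We use the following standard facts about (1); see [BV, KS], and [Ku] for analyticity.

- The equation is globally well posed in $L^2$ and in $H=H^s$. Solutions belong to $W^{1,2}_{\rm loc}((0,1];H^k)$ for every $k$.
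- $S$ maps bounded subsets of $L^2\times E$ to bounded subsets of $H^{s+1}$, and $S:H\times E\to H^{s+1}$ is analytic.
- For $\eta\in K$ we have $\|S(u,\eta)\|_{L^2}\le q\|u\|_{L^2}+C$, with $q<1$.

In case (RD) no restriction on $d$ or $p$ is needed. After subtracting the solution of the forced heat equation, the maximum principle gives $\|u(t)\|_\infty\le C(1+t^{-1/(p-1)})$ for all initial data.

It follows that $X$ is compact and invariant, that it carries every stationary measure, and that $D_uS$ is compact. It remains to check (G), and then condition (iii) of Theorem A in cases (a)–(d).

**Verification of (G).** We use the observability argument of [KNS1], but only for auxiliary deterministic controls.

Let $(\varphi_i)$ be a basis of $\mathcal H$. Choose distinct points $t_{ik}\in(0,1)$ such that $\{t_{ik}\}_{k\ge1}$ is dense for each $i$, and put
$$\zeta=\sum_{i}\sum_{k\ge1}2^{-k}1_{[t_{ik},1]}\,\varphi_i,\qquad\mathcal O=\{\eta^c+\varepsilon\zeta:\ \eta^c\in C([0,1];\mathcal H),\ \varepsilon\ne0\}.$$

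Every submanifold $M$ of finite codimension meets $\mathcal O$. Indeed, take $\eta_*\in M$ and a complement $G$ of $T_{\eta_*}M$ consisting of continuous functions. By the implicit function theorem, $\eta+G$ meets $M$ for all $\eta$ near $\eta_*$. The set $\mathcal O$ is dense and satisfies $\mathcal O+G=\mathcal O$.

Now let $\eta=\sum\eta^i\varphi_i\in\mathcal O$ and $u_0\in H$. We show that $D_\eta S(u_0,\eta)$ has dense range. Let $u(t)$ be the solution, and let $\mathsf R(t)$ be the propagator of the linearised equation from time $t$ to time $1$. Then
$$D_\eta S(u_0,\eta)z=\int_0^1\mathsf R(t)z(t)\,dt.$$
Suppose $w\in H$ is orthogonal to the range, and put $w_t(y)=(w,\mathsf R(t)y)_H$. Then $w_t$ vanishes on $\mathcal H$ for all $t$.

Let $\mathcal V$ be the linear space of continuous polynomial maps $Y:C^\infty\to C^\infty$ such that $w_t(Y(u(t)))=0$ for all $t\in(0,1]$. It contains the constant maps with values in $\mathcal H$. For $y\in W^{1,2}_{\rm loc}((0,1];H^{s+2})$, Duhamel's formula gives
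$$\frac d{dt}w_t(y(t))=w_t\bigl(\dot y-\nu\Delta y+D\mathcal N(u)y\bigr).$$
Taking $y=Y(u)$ with $Y\in\mathcal V$, we obtain
$$\sum_i\eta^i(t)\,w_t\bigl(DY(u)\varphi_i\bigr)+w_t\bigl(Y^\sharp(u)\bigr)=0\quad\text{for a.e. }t,\tag{13}$$
where
$$Y^\sharp(u)=DY(u)\bigl(h+\nu\Delta u-\mathcal N(u)\bigr)-\nu\Delta Y(u)+D\mathcal N(u)Y(u).$$

All terms $w_t(\cdots)$ in (13) are continuous on $(0,1]$. At $t_{ik}$, the function $\eta^i$ jumps and the other components of $\eta$ are continuous. Comparing one-sided limits gives $w_t(DY(u)\varphi_i)=0$ at $t=t_{ik}$, and hence for all $t$ by density. Thus $DY(\cdot)\varphi_i\in\mathcal V$. Equation (13) then gives $Y^\sharp\in\mathcal V$.

For a constant map $Y\equiv y$ in $\mathcal V$, we have $Y^\sharp(u)=-\nu\Delta y+D\mathcal N(u)y$. Differentiating $p-1$ times along $\mathcal H$ shows that the constants $D^p\mathcal N(y,\varphi_{i_1},\dots,\varphi_{i_{p-1}})$ belong to $\mathcal V$. By induction, $w_t$ vanishes on every $\mathcal H_k$.

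For $0<t<1$, parabolic smoothing makes $w_t$ continuous in the $L^2$ norm, so saturation gives $w_t=0$. Letting $t\to1$ gives $w=0$. This proves (G), and Theorems B and A apply.

**Verification of (iii).** Since $X$ is compact in $H$, the $L^1$, $L^2$ and $H$ metrics are uniformly equivalent on it. We may use any of them in (iii).

(a) With zero control, every solution tends to $0$.

(b) The unforced equation is a gradient system with finitely many equilibria, so each trajectory converges to one of them (see [KNS2, proof of Theorem 4.3]). By (C) and continuity, every point can therefore be steered into the basin of the distinguished equilibrium. The zero control then drives it to that equilibrium.

(c) Choose $M$ with $|u|\le M$ for all $u\in X$. Let $u_n^\pm$ be the solutions with initial data $\pm M$, driven by the same noise. By uniqueness, the Cesàro averages of their laws have the same limit. Hence
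$$\inf_n\mathbb E\int(u_n^+-u_n^-)\,dx=0.$$
By the comparison principle, every solution starting in $X$ with this noise lies between $u_n^-$ and $u_n^+$. This gives (iii).

(d) Choose $y_*$ with $f'\ge1$ on $[y_*,\infty)$. Suppose $K$ contains a constant $M$ with $M+\min h>\max_{y\le y_*}f(y)$, and use it as the control at all times. Comparison with $\dot y=M+\min h-f(y)$ shows that every solution eventually stays above $y_*$. From then on, the $L^2$ distance between any two solutions decays exponentially. ∎
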